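# Large-data modified scattering for the defocusing cubic NLS with a quintic perturbation on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp decay and modified scattering for $iu_t+u_{xx}-\beta|u|^2u+W(x)|u|^4u=0$, $\beta>0$, without assuming that the weighted norm of the data or the coefficient $W$ is small. The result holds for all data in $\Sigma$ when the quintic term is defocusing and repulsive. This includes the defocusing cubic–quintic equation. For other coefficients it holds below an explicit mass threshold, which is optimal for $W\equiv1$. For localized $W$ of any size and sign, a global solution has modified scattering if and only if its local mass tends to zero.

## 1. Introduction

We study
$$iu_t+u_{xx}-\beta|u|^2u+W(x)|u|^4u=0,\qquad t\ge1,\quad x\in\mathbb R, \tag{1.1}$$
with $u(1)\in\Sigma=\{f\in H^1:xf\in L^2\}$. We assume
$$\beta>0,\qquad W\in C^2(\mathbb R;\mathbb R),\qquad |W'(x)|+|W''(x)|\le C\langle x\rangle^{-2}. \tag{1.2}$$
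This class contains the constants and all the localized coefficients of Nguyen, Soffer and Vu [NSV]. Their equation has an additional term $i\gamma v_x$, which is removed by $v=e^{-i\gamma x/2+i\gamma^2t/4}u$.

Put $L=x+2it\partial_x$ and
$$u_A(t,x)=t^{-1/2}e^{ix^2/4t}A(x/t)\,e^{-i\beta|A(x/t)|^2\log t}.$$
We say that a solution $u\in C([1,\infty);\Sigma)$ *has modified scattering* if there is $A\in\bigcap_{s<1}H^s$ such that, for all $\varepsilon>0$ and $t\geq 1$,
$$\begin{aligned}&\|u(t)\|_\infty\le Ct^{-1/2},&&\|Lu(t)\|_2\le C_\varepsilon t^\varepsilon,\\ &\|u(t)-u_A(t)\|_\infty\le C_\varepsilon t^{-3/4+\varepsilon},\quad&&\|u(t)-u_A(t)\|_2\le C_\varepsilon t^{-1/2+\varepsilon}.\end{aligned}\tag{1.3}$$

### Previous results

*Small data.* Modified scattering for data small in a weighted norm is due to Hayashi and Naumkin [HN]; see also [LS, IT, JS]. For localized $W$ and any real $\beta$, [NSV, Theorem 3.5] proves the bounds (1.3) when $\|u(1)\|_\Sigma$ is small, with a fixed loss $\varepsilon=C|\beta|\|u(1)\|_\Sigma^2$. For the same data, [NSV, Theorem 4.5] finds an inner scaling limit of the quintic Duhamel tail.

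*Large data.* For the integrable case $W=0$, see Deift and Zhou [DZ2] and, for $L^2$ data, Chen [C]. Deift and Zhou [DZ1] treated perturbations $\epsilon|u|^lu$ with $l>7/2$. Chen, Liu and Tian [CLT] treated localized perturbations with $l>3$. In both works $\epsilon$ must be small in terms of the weighted norm of the data. The large-data completeness theorem of Georgiev and Ozawa [GO] assumes control of the $L^\infty$ norm. Kawamoto–Mizutani [KM] and Shen–Wu [SW] solve the final-state problem for large profiles, which does not determine the behavior of given Cauchy data.

### New results

**Theorem 1.** *Assume (1.2), and let $u(1)\in\Sigma$ satisfy*
$$\|u(1)\|_2^4\ \sup_{x}\big(W(x)-xW'(x)\big)<\frac{3\pi^2}{4}. \tag{1.4}$$
*Then $u$ is global and has modified scattering. The profile $A$ is unique, and $\|A\|_2=\|u(1)\|_2$. The constant $3\pi^2/4$ cannot be increased.*

There are three main cases.

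* If $W\le xW'$, the theorem applies to **every** datum in $\Sigma$. Examples are $W=-c$, $W=-c\langle x\rangle^{-3}$ and $W=-ce^{-x^2}$, for any $c>0$. For such quintic perturbations this removes the small parameter from [DZ1, CLT].
* For every coefficient in [NSV] and $\beta>0$, smallness in $\Sigma$ is replaced by an explicit bound on the mass alone. The loss in the exponents becomes arbitrarily small.
* For $W\equiv1$, the theorem covers all data with mass below that of the quintic ground state.

**Theorem 2.** *Assume (1.2) and $W(x)\to0$ as $|x|\to\infty$. A global solution $u\in C([1,\infty);\Sigma)$, of any size, has modified scattering if and only if $u(t)\to0$ in $L^2_{\rm loc}$.*

The inner limit of [NSV] extends to all these solutions and holds uniformly on the whole line.

**Corollary 3.** *Suppose that $|W|\le C\langle x\rangle^{-2}$ and that $u$ has modified scattering. Put $A_0=A(0)$, $\alpha=\beta|A_0|^2$ and*
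$$\mathfrak D(T,\zeta)=i\int_T^\infty\!\!\int_{\mathbb R} e^{is\zeta^2-i\zeta x}\,W|u|^4u\,dx\,ds,\qquad \mathfrak F_\alpha(\eta)=\int_1^\infty\tau^{-5/2-i\alpha}e^{i\eta^2\tau}d\tau .$$
*Then, for every $\varepsilon>0$,*
$$\sup_{\eta\in\mathbb R}\Big|T^{3/2+i\alpha}\,\mathfrak D(T,\eta/\sqrt T)-i\Big(\int W\Big)|A_0|^4A_0\,\mathfrak F_\alpha(\eta)\Big|\le C_\varepsilon T^{-1/4+\varepsilon}.$$

We do not treat $\beta\le0$. Theorem 1 is false for $\beta<0$, since the cubic equation then has solitons of arbitrarily small mass. Our constants depend on the solution, and we do not claim uniformity on bounded sets of data.

### Conventions and method

Replacing $u$ by $\sqrt{\beta/2}\,u$ and $W$ by $4W/\beta^2$ preserves (1.4), so we take $\beta=2$. We assume $u\ne0$ and write
$$g=e^{-ix^2/4t}u,\qquad F=-W|u|^4,\qquad m(t)=\|u(t)\|_\infty .$$
Then $iu_t+u_{xx}=2|u|^2u+Fu$ and $Lu=2it\,e^{ix^2/4t}g_x$.

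Implicit constants may depend on $W$ and on the solution. We write $X\lessapprox Y$ if $X\le C_\varepsilon t^\varepsilon Y$ for every $\varepsilon>0$. Matrices carry the Hilbert–Schmidt norm, so $|X^{-1}|=|X|$ for $2\times2$ matrices of determinant one.

Both theorems follow from one criterion.

**Proposition 4.** *Assume (1.2). A global solution $u\in C([1,\infty);\Sigma)$ has modified scattering if*
$$\|g_x(t)\|_2^2+\|g(t)\|_4^4\lesssim t^{-1}. \tag{H}$$

Hypothesis (H) gives only $m\lesssim t^{-1/3}$. In Section 3 we improve this to $m\lessapprox t^{-2/5}$. The tool is a higher conserved energy of the cubic equation, applied to a smoothed version of $g$ in the spirit of the $I$-method [CKSTT].

The central step is Section 5, where we show that the Zakharov–Shabat coefficient $a(z)$ of $u(t)$ stays bounded. Off the real axis, $\log|a|$ is almost conserved, with constants that do not depend on the size of $a$. (For the cubic equation, its exact conservation there is the basis of [KT, KVZ].) Because of the factor $e^{ix^2/4t}$, only an interval of length $O(t^{7/10})$ matters at each frequency. A Cauchy estimate then transfers the bound to the real axis.

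Sections 6 and 7 deduce $\|Lu\|_2\lessapprox1$. They use the evolution equation for scattering data from [KN, DZ1] and the Galilean structure exploited in [DZ1]. Section 8 finishes with the ODE argument of [HN].

## 2. Virial estimates

We use the standard local theory in $\Sigma$; see [Caz] or [NSV, Section 2.1]. A solution continues as long as its $H^1$ norm is bounded. It conserves mass and
$$E=\int|u_x|^2+|u|^4-\tfrac13W|u|^6 .$$
With $j=\operatorname{Im}(\bar uu_x)$, it satisfies $\frac d{dt}\|xu\|_2^2=4\int xj$. For $w\in C_c^\infty$ or $w=x$, it also satisfies
$$\frac d{dt}\int wj=\int w'\Big(2|u_x|^2+|u|^4-\tfrac23W|u|^6\Big)-\tfrac12w'''|u|^2+\tfrac13wW'|u|^6. \tag{2.1}$$

**Lemma 2.1.** *Under (1.4), the solution is global and (H) holds. Also, (H) holds for a global solution if $W\to0$ at infinity and $u(t)\to0$ in $L^2_{\rm loc}$.*

*Proof.* Let
$$P(t)=t\int\Big(|g_x|^2+|g|^4-\tfrac13W|g|^6\Big)=tE-\int xj+\frac{\|xu\|_2^2}{4t}.$$
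The identities above give the pseudoconformal law
$$P'(t)=-\|g_x\|_2^2+\tfrac13\int(W-xW')|g|^6 .$$
By (1.2), $W$ has limits at $\pm\infty$ and $xW'\to0$. Evaluating at a maximum of $W$, or at infinity, shows that $\sup W\le\sup(W-xW')$.

Assume (1.4), and apply the sharp inequality $\|f\|_6^6\le\frac4{\pi^2}\|f\|_2^4\|f'\|_2^2$ [We]. It gives $E\gtrsim\|u_x\|_2^2$, so $u$ is global. It also gives $P'\le0$ and $P\gtrsim t(\|g_x\|_2^2+\|g\|_4^4)$. This proves (H).

In the second case,
$$\int(|W|+|xW'|)|g|^6\le\|g\|_2^2\|g_x\|_2^2\int(|W|+|xW'|)|u|^2=o(1)\|g_x\|_2^2 .$$
So the same two inequalities for $P$ hold for large $t$. ∎

From now on we assume (H). In particular,
$$m^3\le3\|g\|_4^2\|g_x\|_2\lesssim t^{-1}. \tag{2.2}$$

**Lemma 2.2.** *Let $n(t)=\sup_x\langle x\rangle^{-1}|u(t,x)|^3$. Then $\int_T^{2T}n\,dt\lesssim T^{-1/5}$ for $T\geq 1$.*

*Proof.* Put $\ell=T^{2/5}$ and $\ell_1=T^{3/5}$. Let $\phi=\theta^4$, where $\theta\in C_c^\infty(-2,2)$ is real and equals $1$ on $[-1,1]$. Then $|\phi''|\lesssim\phi^{1/2}$. Integrate (2.1) over $[T,2T]$ with
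$$w(x)=\int_{x/\ell_1}^{x/\ell}\phi .$$
This function is supported in $X=[-2\ell_1,2\ell_1]$, and $|w|\lesssim\min(1,|x|/\ell)$. By (H),
$$\|u\|_{L^2(X)}\lesssim T^{-1/10},\qquad \|u_x\|_{L^2(X)}\le\|g_x\|_2+\frac{\ell_1}{T}\|u\|_{L^2(X)}\lesssim T^{-1/2}.$$
Hence the boundary terms in time, and the $W$-free terms containing $\phi(x/\ell_1)$ or its derivatives, contribute $O(T^{-3/5})$. The terms containing $W$ contribute $O(T\ell^{-1}T^{-5/3})$, which is smaller. Finally,
$$\tfrac12\ell^{-3}|\phi''(x/\ell)||u|^2\le\tfrac12\ell^{-1}\phi(x/\ell)|u|^4+C\ell^{-5}\mathbf 1_{|x|\le2\ell},$$
and $T\ell^{-4}=T^{-3/5}$. Therefore
$$\int_T^{2T}\!\!\int_{|x|\le\ell}\big(|u_x|^2+|u|^4\big)\lesssim\ell\,T^{-3/5}=T^{-1/5}.$$
Now use
$$\sup_{|x|\le\ell}|u|^3\le\int_{|x|\le\ell}\Big(\frac{|u|^3}{2\ell}+3|u|^2|u_x|\Big)\lesssim\ell^{-3}+\int_{|x|\le\ell}\big(|u_x|^2+|u|^4\big),$$
together with $\langle x\rangle^{-1}|u|^3\lesssim(\ell T)^{-1}$ for $|x|>\ell$. ∎

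## 3. A second pseudoconformal energy

For $0<\delta\le1$, let $\mathsf S=(1+\delta\partial_x)^{-1}$. This is convolution with $\delta^{-1}e^{-x/\delta}\mathbf 1_{x>0}$. It is a contraction on every $L^p$, and $\delta\partial_x\mathsf S$ is a contraction on $L^2$. Put $G=\mathsf Sg\in H^2$, so that
$$g=G+\delta G'.$$

**Proposition 3.1.** *For some fixed $\delta>0$,*
$$\|G''\|_2+\|g\|_6^3+\|gg_x\|_2\lessapprox t^{-1},\qquad m\lessapprox t^{-2/5},\qquad\|G'\|_\infty\lessapprox t^{-3/4}. \tag{3.1}$$
*Consequently,*
$$\|Fu\|_1+\|F_x\|_1\lessapprox t^{-3/2},\qquad\|F_xu\|_{L^1\cap L^2}\lessapprox t^{-2}. \tag{3.2}$$

*Proof.* Until $\delta$ is chosen, all constants are independent of it. The cubic equation $iG_t+G''=2|G|^2G$ conserves
$$\mathcal H(G)=\int|G''|^2+6|G|^2|G'|^2+\big((|G|^2)'\big)^2+2|G|^6;$$
see [FT, KT]. Put $h=\mathcal H(G)^{1/2}$. We have
$$\|G\|_\infty\le m,\quad\delta\|G'\|_\infty\le2m,\quad\|G'\|_2\lesssim t^{-1/2},\quad\|G'\|_4^2\le3mh,\quad\|G'\|_\infty\lesssim t^{-1/4}h^{1/2}. \tag{3.3}$$
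The $L^4$ bound follows from one integration by parts. Also $\|G\|_\infty^5\le5\|G\|_6^3\|GG'\|_2\lesssim h^2$ and $\|g-G\|_\infty\le\|g_x\|_2$. Thus
$$m\lesssim h^{2/5}+t^{-1/2}. \tag{3.4}$$

*The equation for $G$.* Let $\mathsf D=x\partial_x+\frac12$ and $\mathcal N(g)=|g|^4g$. Then
$$g_t=i(g''-2|g|^2g)-t^{-1}\mathsf Dg+iW\mathcal N(g).$$
Since $\mathsf S(xg')=xG'-\delta\mathsf SG'$, we obtain
$$G_t=i(G''-2|G|^2G)-t^{-1}\mathsf DG+t^{-1}\delta\mathsf SG'-2i\,\mathsf S\mathcal Q+i\,\mathsf S(W\mathcal N(g)), \tag{3.5}$$
where
$$\mathcal Q=|g|^2g-(1+\delta\partial_x)(|G|^2G)=\delta^2\big(2G|G'|^2+\bar G\,G'^2\big)+\delta^3|G'|^2G' .$$

We differentiate $\mathcal H(G)$ along (3.5). To justify this, write (3.5) as $G_t=iG''-t^{-1}\mathsf DG+\Xi$, with $\Xi\in C_tH^2$. The linear propagator is a dilation composed with a free Schrödinger propagator. We may therefore approximate $G(1)$ and $\Xi$ by Schwartz functions and pass to the limit in the integrated identity.

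Integration by parts and (3.3) give
$$d\mathcal H(G)\phi=2\operatorname{Re}\langle G'',\phi''\rangle+O\big(m^2h\|\phi\|_2\big). \tag{3.6}$$
Consider the five terms on the right of (3.5).

1. The first term contributes zero.

2. Under $G\mapsto s^{1/2}G(s\,\cdot)$, the quadratic, quartic and sextic parts of $\mathcal H$ scale as $s^4$, $s^3$ and $s^2$. So the second term contributes at most $-2t^{-1}(h^2+\|G''\|_2^2)$.

3. By (3.6) and (2.2), the third term contributes at most $2t^{-1}\|G''\|_2^2+Ct^{-13/6}h$.

4. We have $|\mathcal Q|\lesssim m|G'|^2$ and $|\mathcal Q'|\lesssim\delta^2|G'|(|G'|^2+m|G''|)$. Hence
$$\|(\mathsf S\mathcal Q)''\|_2+m^2\|\mathsf S\mathcal Q\|_2\le\delta^{-1}\|\mathcal Q'\|_2+m^2\|\mathcal Q\|_2\lesssim\big(\delta m\|G'\|_\infty+m^4\big)h.$$

5. Write $(W\mathcal N(g))'=\Xi_1+\delta\,W\,D\mathcal N(g)G''$, where $\Xi_1=W'\mathcal N(g)+W\,D\mathcal N(g)G'$. Then
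$$|\Xi_1'|\lesssim|W''||g|^5+|W'||g|^4(|g'|+|G'|)+m^3|g'||G'|+m^4|G''|,$$
and $|g'||G'|\le|G'|^2+2m|G''|$. Using (1.2) and $\|\delta\partial_x\mathsf S\|_{2\to2}\le1$, we get
$$\|(\mathsf S(W\mathcal N(g)))''\|_2\lesssim n\,(m^2+t^{-5/6})+m^4h .$$
Moreover $m^2\|W\mathcal N(g)\|_2\lesssim m^5\|g\|_4^2\lesssim t^{-13/6}$.

Adding these contributions gives
$$h'+\frac ht\lesssim t^{-13/6}+\big(\delta m\|G'\|_\infty+m^4\big)h+n\,(m^2+t^{-5/6}).$$

*The bootstrap.* Put $Z=1+th$. By (2.2), (3.3) and (3.4),
$$Z'\le C\big(t^{-7/6}+\delta t^{-13/12}Z^{1/2}\big)Z+Ct^{1/5}n\,Z^{4/5},\qquad Z(1)\le C/\delta .$$
Lemma 2.2 gives $\int_1^ts^{1/5}n\,ds\lesssim1+\log t$. As long as
$$\delta\int_1^ts^{-13/12}Z^{1/2}\,ds\le1, \tag{3.7}$$
Gronwall's inequality for $Z^{1/5}$ yields $Z\lesssim\delta^{-1}+\log^5t$. The left side of (3.7) is then $O(\delta^{1/2})$. Fix $\delta$ so small that it is at most $1/2$. By continuity, (3.7) holds for all $t$, and so $h\lessapprox t^{-1}$.

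Now (3.1) follows from (3.3), (3.4) and $g=G+\delta G'$. Since $|F_x|\lesssim|W'||g|^4+|g|^3|g_x|$, we also have
$$\|Fu\|_1\lesssim\|g\|_4^2\|g\|_6^3,\qquad\|F_x\|_1\lesssim m^4+\|g\|_4^2\|gg_x\|_2,$$
$$\|F_xu\|_{L^1\cap L^2}\lesssim m^5+(\|g\|_6^3+m^3)\|gg_x\|_2 .$$
These give (3.2). ∎

## 4. Scattering data

For a potential $u$, consider the Zakharov–Shabat system
$$\phi'=\left(iz\sigma+\begin{pmatrix}0&u\\\bar u&0\end{pmatrix}\right)\phi,\qquad\sigma=\tfrac12\sigma_3=\operatorname{diag}(\tfrac12,-\tfrac12). \tag{4.1}$$
If $\phi$ solves (4.1) at $z$, then $\phi^*=(\bar\phi_2,\bar\phi_1)^{\mathsf T}$ solves it at $\bar z$. Every solution satisfies
$$\big(|\phi_2|^2-|\phi_1|^2\big)'=(\operatorname{Im}z)\,|\phi|^2. \tag{4.2}$$
We write $\lambda$ for real values of $z$. We use the following known facts [FT, Z, DZ2], in the normalization of [DZ2].

**(S1)** For $u\in L^1$ and $\operatorname{Im}z\ge0$, there are Jost solutions with $e^{-izx/2}\psi\to e_1$ as $x\to+\infty$ and $e^{izx/2}\varphi\to e_2$ as $x\to-\infty$. These normalized functions are bounded, continuous, and holomorphic in $\operatorname{Im}z>0$. They tend to $e_1$ and $e_2$ as $|z|\to\infty$. They depend continuously on $u\in L^1$, uniformly in $(x,z)$. The function $a(z)=\det(\psi,\varphi)$ is independent of $x$ and satisfies $|a|\ge1$.

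**(S2)** On the real axis, $\varphi=a\psi^*+b\psi$ with $|a|^2-|b|^2=1$. The reflection coefficient $r=b/\bar a$ satisfies $1-|r|^2=|a|^{-2}$ and
$$\|r\|_2^2\le\int\log|a|^2\,d\lambda=2\pi\|u\|_2^2.$$

**(S3)** Let $u\in\Sigma$. Put $M(x,z)=(\psi/a,\varphi)e^{-izx\sigma}$ for $\operatorname{Im}z>0$. For $\operatorname{Im}z<0$, put $M(x,z)=\sigma_1\overline{M(x,\bar z)}\sigma_1$, where $\sigma_1$ exchanges the two coordinates. With $\Phi=(\varphi^*,\varphi)$, the boundary values on $\mathbb R$ are
$$M_+e^{i\lambda x\sigma}=\Phi\begin{pmatrix}1&0\\-\bar r&1\end{pmatrix},\qquad M_-e^{i\lambda x\sigma}=\Phi\begin{pmatrix}1&-r\\0&1\end{pmatrix}. \tag{4.3}$$
Thus $\det M=1$, $|M_\pm|\asymp|\Phi|$, and
$$M_+=M_-V(re^{i\lambda x}),\qquad V(s)=\begin{pmatrix}1-|s|^2&s\\-\bar s&1\end{pmatrix}.$$
The potential is recovered by $u(x)=-i\lim_{z\to i\infty}zM_{12}(x,z)$.

**(S4)** The map $u\mapsto r$ is a homeomorphism from $\Sigma$ onto $\{r\in\Sigma:\|r\|_\infty<1\}$. It maps Schwartz functions to Schwartz functions. Under the cubic flow ($W=0$), both $a$ and $e^{it\lambda^2}r$ are constant in time.

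**(S5)** ([DZ2, Theorem 1.10 in the arXiv version].) Let $u^0$ solve the cubic equation, with reflection coefficient $r_0\in\Sigma$ at time $0$. For every $\varepsilon>0$, uniformly in $x$ as $t\to\infty$,
$$u^0(t,x)=t^{-1/2}\alpha_0(x/2t)\,e^{ix^2/4t-i\nu(x/2t)\log2t}+O(t^{-3/4+\varepsilon}).$$
Here $\nu=-\frac1{2\pi}\log(1-|r_0|^2)$, $|\alpha_0|^2=\nu/2$, and
$$\arg\alpha_0(z)=\frac1\pi\int_{-\infty}^z\log(z-s)\,d\log(1-|r_0(s)|^2)+\frac\pi4+\arg\Gamma(i\nu(z))+\arg r_0(z).$$

If $r_0\in C_c^\infty$, then $\alpha_0,\nu\in C_c^\infty$. Indeed, $\sqrt\nu/|r_0|$ and $\arg\Gamma(i\nu)=\arg\Gamma(1+i\nu)-\pi/2$ are smooth functions of $|r_0|^2$.

We also need a comparison identity. Let $M$ and $\widehat M$ have determinant one, be holomorphic off $\mathbb R$ with continuous boundary values, and tend to $I$ at infinity. Suppose that their jumps are $V(s)$ and $V(\hat s)$, with $s,\hat s\in L^1\cap L^\infty$. Cauchy's theorem gives
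$$\widehat MM^{-1}=I+\mathcal C\Big[\widehat M_-\big(V(\hat s)-V(s)\big)M_+^{-1}\Big],\qquad\mathcal Cf(z)=\frac1{2\pi i}\int\frac{f(\lambda)}{\lambda-z}\,d\lambda, \tag{4.4}$$
because the bracket is the additive jump of $\widehat MM^{-1}$. The boundary operators $\mathcal C_\pm$ are bounded on $L^p$ for $1<p<\infty$.

We apply these constructions to $u(t)$ and set
$$\tilde r(t,\lambda)=e^{it\lambda^2}r(t,\lambda),\qquad B(t)=\sup_{x,\lambda\in\mathbb R}|\Phi(t,x,\lambda)|,\qquad\chi=\psi^*/\bar a=e^{-i\lambda x/2}M_-e_2 .$$
The function $B$ is bounded on bounded time intervals.

**Lemma 4.1** (cf. [KN, DZ1]). *For $\operatorname{Im}z\ge0$ and $\lambda\in\mathbb R$,*
$$\partial_ta=i\int F\,(u\psi_2\varphi_2+\bar u\psi_1\varphi_1)\,dx,\qquad\partial_t\tilde r=-ie^{it\lambda^2}\int F\,(u\chi_2^2+\bar u\chi_1^2)\,dx. \tag{4.5}$$

*Proof.* Let $\phi^\pm$ be Jost solutions normalized at $\pm\infty$. Differentiate in $x$ the Wronskian of solutions for two nearby potentials, and integrate. This shows that the variation of $\det(\phi^-,\phi^+)$ in the direction $v$ is
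$$\int(v\phi_2^-\phi_2^+-\bar v\phi_1^-\phi_1^+)\,dx.$$
On the real axis, $b=\det(\varphi,\psi^*)$, $\bar a=\det(\varphi^*,\psi^*)$ and $\bar a\varphi-b\varphi^*=\psi^*$. So the variation of $r$ is $\int(v\chi_2^2-\bar v\chi_1^2)\,dx$.

For a $C^1$ curve of Schwartz potentials, (S4) accounts for the cubic vector field. The derivatives of $a$ and $\tilde r$ are therefore given by these formulas, with the factor $e^{it\lambda^2}$ for $\tilde r$, at $v=u_t-i(u_{xx}-2|u|^2u)$.

Apply this to $u_k=e^{it\partial_x^2}\Pi_ke^{-it\partial_x^2}u$, where $\Pi_k$ projects onto the first $k$ Hermite functions. Then $u_k\to u$ and $v_k\to-iFu$ in $\Sigma$, locally uniformly in time. By (S1), the time-integrated identities pass to the limit. ∎

## 5. The coefficient $a$ stays bounded

In Sections 5 and 6 we write
$$R=t^{7/10},\qquad y=x-2t\lambda .$$

Let $\phi$ solve (4.1) at a real $\lambda$, with $|\phi_2|^2-|\phi_1|^2=1$. The function $k=e^{-ix^2/4t}\phi_1/\phi_2$ takes values in the unit disc. It satisfies $|\phi|^2=(1+|k|^2)/(1-|k|^2)$ and
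$$\mathcal E[k]:=k'+\frac{iy}{2t}k-g+\bar gk^2=0 .$$
By (4.2), the flow maps of this Riccati equation are automorphisms of the disc. They preserve the hyperbolic distance $d$ associated with $|dk|/(1-|k|^2)$.

Let $k_0$ be locally absolutely continuous with $|k_0|\le\frac12$. Pulling $k_0$ back by the flow and estimating the length of the resulting curve gives
$$\big|d(k,k_0)(x_2)-d(k,k_0)(x_1)\big|\le\tfrac43\int_{x_1}^{x_2}|\mathcal E[k_0]|\,dx. \tag{5.1}$$

**Lemma 5.1.** *For all large $t$ and all real $\lambda$,*
$$|\varphi_1/\varphi_2|\le t^{-1/21}\ \text{ where }y\le-R,\qquad|\psi_2/\psi_1|\le t^{-1/21}\ \text{ where }y\ge R.$$

*Proof.* On $|y|\ge R$, take
$$k_0=\frac{2t}{iy}\,g+\frac{4t^2}{y^2}\,G' .$$
By (3.1), $|k_0|\lessapprox t^{-1/10}$ there. Since $g'-G'=\delta G''$,
$$\mathcal E[k_0]=\Big(\frac{2t\delta}{iy}+\frac{4t^2}{y^2}\Big)G''-\frac{2t}{iy^2}\,g-\frac{8t^2}{y^3}\,G'+\bar gk_0^2 .$$
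Hölder's inequality and (3.1) give
$$\begin{aligned}\int_{|y|\ge R}|\mathcal E[k_0]|\lesssim{}&\Big(\frac t{R^{1/2}}+\frac{t^2}{R^{3/2}}\Big)\|G''\|_2+\frac{tm}R+\frac{t^2}{R^2}\|G'\|_\infty\\&+\frac{t^2}{R^{3/2}}\|g\|_6^3+\frac{t^4}{R^4}\,m\|G'\|_2^2\ \lessapprox\ t^{-1/20}.\end{aligned}$$
Apply (5.1) with $\phi=\varphi$ on the left half-line and $\phi=\psi^*$ on the right. In each case both $k$ and $k_0$ tend to zero at the infinite endpoint. ∎

Define
$$\mathfrak a(t)=\sup_{\lambda}|a(t,\lambda)|,\qquad\mathfrak a_\kappa(t)=\sup_\lambda|a(t,\lambda+i\kappa)|.$$
By the maximum principle, $\mathfrak a_\kappa\le\mathfrak a$.

Given $\lambda_0\in\mathbb R$, put $x_\pm=2t\lambda_0\pm2R$ and $J=[x_-,x_+]$. Let $Y(x,z)$ be the fundamental matrix of (4.1) with $Y(x_-,z)=I$. The transfer matrix $\mathcal T(z)=Y(x_+,z)$ is entire and has determinant one.

**Lemma 5.2.** *There are absolute constants $c,C>0$ such that, for all large $t$ and all $\lambda_0$,*
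$$|\mathcal T(z)|+R^{-1}|\partial_z\mathcal T(z)|\le C\mathfrak a(t)\qquad\text{for }|z-\lambda_0|\le\tfrac1{2R}, \tag{5.2}$$
$$\log\mathfrak a(t)\le\log\mathfrak a_\kappa(t)+C\big(t^{-1/21}+\kappa R\big)\qquad\text{for }0<\kappa\le c/R. \tag{5.3}$$

*Proof.* Let $p_+=(\psi_2/\psi_1)(x_+,z)$ and $p_-=(\varphi_1/\varphi_2)(x_-,z)$. By (4.2), these functions are holomorphic and bounded by $1$ in the upper half-plane. By Lemma 5.1, they are bounded by $t^{-1/21}$ on the real interval $|\lambda-\lambda_0|\le R/2t$. The Poisson formula gives
$$|p_\pm|\le t^{-1/21}+Ct/R^2\le2t^{-1/21}\quad\text{on }D_+=\{|z-\lambda_0|\le1/R,\ \operatorname{Im}z\ge0\}.$$

For $\operatorname{Im}z\ge0$, apply (4.2) to the solution equal to $e_2$ at $x_-$ and to the solution equal to $e_1$ at $x_+$. This gives
$$|\mathcal T_{22}|^2\ge1+\max(|\mathcal T_{12}|^2,|\mathcal T_{21}|^2).$$
Since $\det\mathcal T=1$, also $|\mathcal T_{11}|\le|\mathcal T_{22}|$.

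Evaluating the Wronskian $a$ at $x_+$, we find on $D_+$ that
$$\begin{aligned}a&=\psi_1(x_+)\varphi_2(x_-)\big(\mathcal T_{22}+p_-\mathcal T_{21}-p_+\mathcal T_{12}-p_+p_-\mathcal T_{11}\big)\\&=\psi_1(x_+)\varphi_2(x_-)\,\mathcal T_{22}\,\big(1+O(t^{-1/21})\big).\end{aligned}$$
The functions $e^{-izx_+/2}\psi_1(x_+)$ and $e^{izx_-/2}\varphi_2(x_-)$ are the coefficients $a$ of the potentials $u\mathbf 1_{x>x_+}$ and $u\mathbf 1_{x<x_-}$. So they have modulus at least one. At $z=\lambda_0$ their moduli equal $(1-|p_\pm|^2)^{-1/2}$. Therefore
$$|\mathcal T_{22}(z)|\le(1+Ct^{-1/21})\,e^{2R\operatorname{Im}z}\,|a(z)|\quad\text{on }D_+, \tag{5.4}$$
$$|a(\lambda_0)|\le(1+Ct^{-1/21})\,|\mathcal T_{22}(\lambda_0)|. \tag{5.5}$$

By (5.4) and the symmetry $|\mathcal T(\bar z)|=|\mathcal T(z)|$, we have $|\mathcal T|\le C\mathfrak a$ on the full disc $|z-\lambda_0|\le1/R$. Cauchy's estimate proves (5.2).

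In particular, $|\mathcal T_{22}(\lambda_0)|\le|\mathcal T_{22}(\lambda_0+i\kappa)|+C\kappa R\,\mathfrak a$. Combine this with (5.4) and (5.5), and take the supremum over $\lambda_0$. We obtain
$$\mathfrak a\le\mathfrak a_\kappa+C(t^{-1/21}+\kappa R)\,\mathfrak a,$$
which gives (5.3). ∎

**Proposition 5.3.** *We have $\sup_{t\ge1}\mathfrak a(t)<\infty$. Equivalently, $\rho:=\sup_{t\geq1}\|r(t)\|_\infty<1$.*

*Proof.* Let $\operatorname{Im}z=\kappa>0$. From (4.1), $|(|\psi|^2)'|\le(\kappa+2m)|\psi|^2$. Hence (4.2) gives
$$|\psi_1(x)|^2-|\psi_2(x)|^2=\kappa\int_x^\infty|\psi|^2\ge\frac\kappa{\kappa+2m}|\psi(x)|^2 .$$
Also $|\varphi_1|\le|\varphi_2|$. It follows that
$$|a|\ge|\varphi_2|\,(|\psi_1|-|\psi_2|)\ge\frac{\kappa}{2(\kappa+2m)}|\psi||\varphi| .$$
By (4.5),
$$\big|\partial_t\log|a(t,z)|\big|\le2(1+2m/\kappa)\|Fu\|_1 .$$

Take $T$ large, $T\le t\le2T$ and $\kappa=T^{-3/4}$. By (3.1) and (3.2), the right side is $\lessapprox t^{-23/20}$. Thus
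$$\log\mathfrak a_\kappa(t)\le\log\mathfrak a_\kappa(T)+CT^{-1/10}\le\log\mathfrak a(T)+CT^{-1/10}.$$
Since $\kappa R\lesssim T^{-1/20}$, (5.3) yields
$$\log\mathfrak a(t)\le\log\mathfrak a(T)+CT^{-1/21},\qquad T\le t\le2T .$$
The errors are summable over dyadic $T$. ∎

## 6. The Jost solutions grow more slowly than any power

By Proposition 5.3 and (S2), $|\psi|\asymp|\varphi|\asymp|\Phi|$ on the real axis.

**Lemma 6.1.** *We have $B^2\lessapprox t^{3/10}$. For large $t$ and all $x$,*
$$|\Phi(x,\lambda_0)|\lesssim|\Phi(x,\lambda)|\qquad\text{whenever }|\lambda-\lambda_0|\le1/R. \tag{6.1}$$
*Moreover, $\tilde r(t)$ converges uniformly to some $r_\infty\in C_0(\mathbb R)$.*

*Proof.* If $x\notin J$, Lemma 5.1 gives $|\Phi(x,\lambda_0)|\lesssim1$. Since always $|\Phi|\ge1$, it suffices to prove the first two assertions for $x\in J$. There $\Phi(x,\lambda)=Y(x,\lambda)\Phi(x_-,\lambda)$. Lemma 5.1 shows that $|\Phi|\asymp|Y|$ for $|\lambda-\lambda_0|\le1/R$.

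For real $\lambda$ we have $Y^{-1}=\sigma_3Y^\dagger\sigma_3$. Variation of constants gives
$$\mathcal T^{-1}\partial_z\mathcal T=\int_JY^{-1}i\sigma Y\,dx=\frac i2\,\sigma_3\int_JY^\dagger Y\,dx .$$
Multiply by $\sigma_3$, take the trace and use (5.2). The result is
$$\int_J|Y(x,\lambda_0)|^2\,dx\lesssim R. \tag{6.2}$$
Since $|(|Y|^2)'|\le2m|Y|^2$, we get $|Y|^2\lesssim1+mR\lessapprox t^{3/10}$ on $J$.

Next let $Y_0=Y(\cdot,\lambda_0)$. The matrix $X=Y_0^{-1}Y(\cdot,\lambda)$ solves
$$X'=i(\lambda-\lambda_0)Y_0^{-1}\sigma Y_0X,\qquad X(x_-)=I.$$
By (6.2) and Gronwall's inequality, $|X^{-1}|=|X|\lesssim1$ on $J$. This proves (6.1).

Finally, (4.5) and (3.2) give $\|\partial_t\tilde r\|_\infty\lesssim B^2\|Fu\|_1\lessapprox t^{-6/5}$, which is integrable. ∎

We improve the bound on $B$ by comparison with a solution of the cubic equation. Uniform $L^p$ estimates for these Riemann–Hilbert problems originate with Deift and Zhou [DZ3]. A bound like the next one is obtained by the $\bar\partial$ method, and used to control the resolvent in $L^p$, in [CLT]. We give a direct proof.

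**Lemma 6.2.** *Let $r_0\in C_c^\infty$ with $\|r_0\|_\infty\le\rho$, and let $u^0$ be the cubic solution in (S5). Its Jost matrix satisfies $\sup_{x,\lambda}|\Phi^0|\le C(\rho)$ for all $t\ge t_0(r_0)$. The constant $C(\rho)$ depends only on $\rho$.*

*Proof.* By Lemma 2.1, $u^0$ satisfies (H), so Lemma 5.1 applies to it. Fix $\lambda=\lambda_0$. Since $|a^0|\le(1-\rho^2)^{-1/2}$, the claim holds for $x\notin J$.

On $J$, use (S5) to write $e^{-ix^2/4t}u^0=g_{\rm as}+e$, where $g_{\rm as}$ is the leading term. Then
$$|g_{\rm as}|\le\|\alpha_0\|_\infty t^{-1/2},\qquad|g_{\rm as}'|\le C(r_0)\,t^{-3/2}\log2t,\qquad\int_J|e|=o(1).$$
The last estimate is uniform in $\lambda_0$ and uses $7/10<3/4$.

Put $\Lambda=1+2\|\alpha_0\|_\infty\le C(\rho)$ and
$$k_0=\zeta_0\,g_{\rm as},\qquad\zeta_0=\frac{-2ity}{y^2+\Lambda^2t}.$$
Then $|\zeta_0|\le\sqrt t/\Lambda$, so $|k_0|\le\frac12$. For the potential $u^0$,
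$$\mathcal E[k_0]=\Big(\zeta_0'-\frac{\Lambda^2t}{y^2+\Lambda^2t}+\zeta_0^2|g_{\rm as}|^2\Big)g_{\rm as}+\zeta_0g_{\rm as}'-e+\bar ek_0^2 .$$
The first term is bounded by $C(\rho)\sqrt t/(y^2+t)$. The others are $o(1)$ in $L^1(J)$. Thus $\int_J|\mathcal E[k_0]|\le C(\rho)$ for large $t$. Apply (5.1) to $\varphi^0$, starting at $x_-$. ∎

**Proposition 6.3.** $B(t)\lessapprox1$.

*Proof.* Fix $2<p<\infty$, and let $\varepsilon_0>0$ be small in terms of $p$ and $\rho$ only. Choose $r_0\in C_c^\infty$ with $\|r_0\|_\infty\le\rho$ and $\|r_0-r_\infty\|_\infty<\varepsilon_0$. Let $M^0$ be the matrix in (S3) for $u^0(t)$. For fixed $(t,x)$, put
$$N=M_-(M_-^0)^{-1},\qquad\Delta=M_-^0\Big[V\big(\tilde r\,e^{i(\lambda x-t\lambda^2)}\big)-V\big(r_0\,e^{i(\lambda x-t\lambda^2)}\big)\Big](M_+^0)^{-1}.$$
By (4.4), $N-I=\mathcal C_-(N\Delta)$. For large $t$, Lemmas 6.1 and 6.2 and (S2) give
$$\|\Delta\|_{L^\infty_\lambda}\le C(\rho)\,\varepsilon_0,\qquad\|\Delta\|_{L^2_\lambda}\le C(\rho)\big(\|r\|_2+\|r_0\|_2\big),$$
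uniformly in $x$. Since $N$ is bounded in $\lambda$, we have $N-I\in L^p$, and
$$\|N-I\|_p\le c_p\|\Delta\|_\infty\|N-I\|_p+c_p\|\Delta\|_p .$$
With $c_pC(\rho)\varepsilon_0\le\frac12$, it follows that $\|N-I\|_p$ is bounded uniformly in $x$ and large $t$.

By Lemma 6.2, $|\Phi|\lesssim1+|N-I|$. Averaging (6.1) over $|\lambda-\lambda_0|\le1/R$ gives $B\le C_p(1+R^{1/p})$. Since $p$ is arbitrary, the claim follows. ∎

## 7. The weighted estimate

Put $\vartheta=(x-2t\lambda)^2/4t$ and $\widetilde M=e^{-i\frac{x^2}{4t}\sigma}Me^{i\frac{x^2}{4t}\sigma}$. The jump of $\widetilde M$ is $V(\tilde r(\lambda)e^{-i\vartheta})$.

The phase $\vartheta$ is invariant under $(x,\lambda)\mapsto(x+2t\tau,\lambda+\tau)$. So the matrix
$$\widetilde M^\tau(x,z)=\widetilde M(x+2t\tau,z+\tau)$$
has jump $V(\tilde r(\lambda+\tau)e^{-i\vartheta})$. By (4.4),
$$\widetilde M^\tau\widetilde M^{-1}=I+\mathcal C\Big[\widetilde M^\tau_-\,e^{-i\vartheta\sigma}\big(V(\tilde r(\cdot+\tau))-V(\tilde r)\big)e^{i\vartheta\sigma}\,\widetilde M_+^{-1}\Big]. \tag{7.1}$$

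**Proposition 7.1.** $\|\partial_\lambda\tilde r(t)\|_2\lessapprox1$.

*Proof.* For $\tau>0$, let $\omega_\tau(t)=\|\tilde r(t,\cdot+\tau)-\tilde r(t)\|_2$. Set
$$\Theta(x,\lambda)=e^{it\lambda^2}\chi_1\chi_2=e^{i\vartheta}(\widetilde M_-)_{12}(\widetilde M_-)_{22}.$$
By (4.1), $\Theta_x=e^{it\lambda^2}(u\chi_2^2+\bar u\chi_1^2)$. Integrating by parts in (4.5) gives
$$\partial_t\tilde r=i\int F_x\,\Theta\,dx .$$
Write
$$\Theta(x,\lambda+\tau)-\Theta(x,\lambda)=\big[\Theta(x+2t\tau,\lambda+\tau)-\Theta(x,\lambda)\big]-\int_0^{2t\tau}\Theta_x(x+\xi,\lambda+\tau)\,d\xi .$$

By (7.1), $\|\widetilde M_-^\tau-\widetilde M_-\|_{L^2_\lambda}\lesssim B^3\omega_\tau$. Hence the bracket has $L^2_\lambda$ norm $O(B^4\omega_\tau)$, uniformly in $x$.

For the integral term, (4.4) with one trivial jump gives $\|M_--I\|_{L^2_\lambda}\lesssim B$. So $\chi_2^2-e^{-i\lambda x}$ and $\chi_1^2$ are $O(B^2)$ in $L^2_\lambda$, uniformly in $x$. Plancherel's theorem and Minkowski's inequality give
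$$\Big\|\int(v\chi_2^2+\bar v\chi_1^2)\,dx\Big\|_{L^2_\lambda}\lesssim B^2\|v\|_{L^1\cap L^2}.$$
We apply this with $v=F_x(\cdot-\xi)\,u$, recalling that $F$ is real. Altogether,
$$\omega_\tau(t)\le\omega_\tau(1)+C\int_1^t\Big(B^4\|F_x\|_1\,\omega_\tau+B^2\int_0^{2s\tau}\|F_x(\cdot-\xi)\,u\|_{L^1\cap L^2}\,d\xi\Big)ds .$$

The coefficient $B^4\|F_x\|_1$ is integrable on $[1,\infty)$, by (3.2) and Proposition 6.3. Apply Gronwall's inequality, divide by $\tau$ and let $\tau\downarrow0$. Since $\tilde r(1)\in H^1$ by (S4), we obtain
$$\|\partial_\lambda\tilde r(t)\|_2\lesssim1+\int_1^ts\,B^2\|F_xu\|_{L^1\cap L^2}\,ds\lessapprox1 .\qquad∎$$

The next lemma is a fixed-time statement about arbitrary potentials.

**Lemma 7.2.** *Let $u\in\Sigma$, $t\ge1$, $2\le q<\infty$ and $\mu=1+\sqrt t\,\|u\|_\infty$. Then*
$$\|Lu\|_2\le C(q,\|u\|_2)\,B^2\Big(t^{1/q}\mu^3+\mu\,t^{-1/4}\|Lu\|_2\Big)\|\partial_\lambda\tilde r\|_2 .$$

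*Proof.* By (S1) and (S4), all these quantities are continuous on $\Sigma$. So we may assume that $u$, and hence $r$, is Schwartz.

*Step 1: a formula for $Lu$.* Take the coefficient of $1/z$ in the $(1,2)$ entry of (7.1), and use (S3). Divide by $\tau$ and let $\tau\to0$. This gives
$$2t\,g_x=\frac1{2\pi}\int\Big[\widetilde M_-e^{-i\vartheta\sigma}\,\partial_\lambda V(\tilde r)\,e^{i\vartheta\sigma}\widetilde M_+^{-1}\Big]_{12}d\lambda .$$
By (4.3), $\widetilde M_\pm e^{-i\vartheta\sigma}=e^{-i\frac{x^2}{4t}\sigma}\Phi\,c_\pm(\lambda)$. Here $c_\pm$ are independent of $x$, have determinant one, and are bounded by an absolute constant. Hence
$$Lu(x)=\int\big[\Phi(x,\lambda)K(\lambda)\Phi(x,\lambda)^{-1}\big]_{12}\,d\lambda,\qquad|K|\le C|\partial_\lambda\tilde r| .$$
The second column of $\Phi^{-1}$ is $(-\Phi_{12},\Phi_{11})^{\mathsf T}$. By duality, it suffices to prove
$$\Big\|\int v\,\Phi_{1j}\Phi_{1k}\,dx\Big\|_{L^2_\lambda}\lesssim B^2\Big(t^{1/q}\mu^3+\mu\,t^{-1/4}\|Lu\|_2\Big)\|v\|_2 \tag{7.2}$$
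for $v\in C_c^\infty$ and $j,k\in\{1,2\}$.

*Step 2: reduction to amplitudes of bounded variation.* With $y=x-2t\lambda$, put
$$\zeta(y)=\frac{2t}{\sqrt t+iy},\qquad f_j=e^{-i\lambda x/2}\big(\Phi_{1j}-\zeta u\,\Phi_{2j}\big).$$
We have $|\zeta u|\le2\mu$, $|\zeta'|\le t^{-1/2}|\zeta|$ and $\|\zeta\|_2\lesssim t^{3/4}$. If $q'$ is the dual exponent of $q$, then $\|\zeta\|_{q'}\lesssim t$ and $\|u\|_q\lesssim\mu t^{-1/2+1/q}$. Thus
$$\|\zeta\|_{q'}\|u\|_q\lesssim\mu\,t^{1/2+1/q}. \tag{7.3}$$
Using (4.1) and $1-\frac{iy}{2t}\zeta=\frac\zeta{2\sqrt t}$, we compute
$$e^{i\lambda x/2}f_j'=e^{ix^2/4t}\Big(\frac{\zeta g}{2\sqrt t}-\zeta'g-\zeta g'\Big)\Phi_{2j}-\zeta|u|^2\Phi_{1j}.$$
Therefore, uniformly in $\lambda$,
$$\|f_j\|_{L^\infty_x}\lesssim B\mu,\qquad\|f_j'\|_{L^1_x}\lesssim B\big(t^{1/q}\mu^2+t^{-1/4}\|Lu\|_2\big). \tag{7.4}$$
Moreover,
$$\Phi_{1j}\Phi_{1k}=e^{i\lambda x}f_jf_k+O\big(B^2\mu\,|\zeta u|\big).$$

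*Step 3: proof of (7.2).* Integration by parts gives
$$\Big|\int v\,e^{i\lambda x}f_jf_k\,dx\Big|\le\big(\|f_jf_k\|_\infty+\|(f_jf_k)'\|_1\big)\,\sup_s\Big|\int_s^\infty v\,e^{i\lambda x}dx\Big| .$$
By the Carleson–Hunt theorem [G], the last supremum has $L^2_\lambda$ norm at most $C\|v\|_2$. With (7.4), this bounds the main term by the right side of (7.2).

For the error term, the inequalities of Young and Hölder and (7.3) give
$$\Big\|\int|v(x)u(x)|\,|\zeta(x-2t\lambda)|\,dx\Big\|_{L^2_\lambda}\le(2t)^{-1/2}\|\zeta\|_{q'}\|u\|_q\|v\|_2\lesssim\mu\,t^{1/q}\|v\|_2 .$$
This proves (7.2). ∎

**Proposition 7.3.** $\|Lu(t)\|_2\lessapprox1$.

*Proof.* By (3.1), $\mu\lessapprox t^{1/10}$. Lemma 7.2 and Propositions 6.3 and 7.1 give
$$\|Lu\|_2\lessapprox\mu^3+t^{-3/20}\|Lu\|_2 .$$
For large $t$ the last term is absorbed, so $\|Lu\|_2\lessapprox\mu^3$.

On the other hand, $m^4\le4\|g\|_6^3\|g_x\|_2\lessapprox t^{-2}\|Lu\|_2$. Thus $\mu^4\lessapprox1+\|Lu\|_2$. It follows that $\|Lu\|_2\lessapprox(1+\|Lu\|_2)^{3/4}$, which proves the claim. ∎

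## 8. Proofs of the main results

**Proof of Proposition 4.** Let $U(t,\xi)=\sqrt t\,g(t,t\xi)$. By mass conservation and Proposition 7.3, $\|U\|_{H^1}\lessapprox1$. The equation becomes
$$iU_t+t^{-2}U_{\xi\xi}=2t^{-1}|U|^2U-t^{-2}W(t\xi)|U|^4U .$$
Since $\|\partial_\xi[W(t\xi)]\|_2\lesssim t^{1/2}$, the last term is $\lessapprox t^{-3/2}$ in $H^1$.

Put $w=e^{it^{-1}\partial_\xi^2}U$. We have
$$\|(e^{it^{-1}\partial_\xi^2}-1)f\|_2\lesssim t^{-1/2}\|f'\|_2,\qquad\|(e^{it^{-1}\partial_\xi^2}-1)f\|_\infty\lesssim t^{-1/4}\|f'\|_2. \tag{8.1}$$
Applying these to $U$ and $|U|^2U$ gives
$$iw_t=2t^{-1}|w|^2w+\mathcal R,\qquad\|\mathcal R\|_2\lessapprox t^{-3/2},\qquad\|\mathcal R\|_\infty\lessapprox t^{-5/4}.$$
Since $\partial_t|w|\le|\mathcal R|$, the function $w$ is bounded. By (8.1), so is $U$. This is the estimate $\|u\|_\infty\lesssim t^{-1/2}$.

The function $Z=w\,e^{2i|w|^2\log t}$ satisfies $|Z_t|\lesssim(1+\log t)|\mathcal R|$. Hence it has a limit $A$, with
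$$\|Z-A\|_2\lessapprox t^{-1/2},\qquad\|Z-A\|_\infty\lessapprox t^{-1/4}.$$
We have $w=Ze^{-2i|Z|^2\log t}$. On bounded sets, the map $z\mapsto ze^{-2i|z|^2\log t}$ has Lipschitz constant $O(1+\log t)$. Together with (8.1), this proves the two asymptotic estimates in (1.3).

Finally, $\|Z\|_{H^1}\lessapprox1$. By interpolation, $\sum_k\|Z(2^{k+1})-Z(2^k)\|_{H^s}<\infty$ for every $s<1$. So $A\in H^s$. ∎

**Proof of Theorems 1 and 2.** Lemma 2.1 and Proposition 4 give modified scattering. The converse in Theorem 2 follows from the decay of $\|u\|_\infty$.

The $L^2$ asymptotics give $\|A\|_2=\|u(1)\|_2$. They also show that two profiles of the same solution have the same modulus. The two profiles then have the same phase correction, so they coincide.

For optimality, take $W\equiv1$. For each $\omega>0$ there is a standing wave $e^{i\omega t}\phi(x)$, where $\phi$ is positive, even and exponentially decaying, and
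$$(\phi')^2=\omega\phi^2+\phi^4-\tfrac13\phi^6 .$$
Let $s_\omega$ be the positive root of $\omega+s-s^2/3$. Then
$$\|\phi\|_2^2=\int_0^{s_\omega}\frac{ds}{\sqrt{\omega+s-s^2/3}}\longrightarrow\frac{\sqrt3\,\pi}2\qquad(\omega\to\infty).$$
These solutions do not decay in time, and $\|\phi\|_2^4\to3\pi^2/4$. ∎

**Proof of Corollary 3.** We have
$$|g(s,x)-g(s,0)|\le|x|^{1/2}\|g_x(s)\|_2\le C_\varepsilon|x|^{1/2}s^{-1+\varepsilon},\qquad|e^{ix^2/4s}-1|\lesssim|x|^{1/2}s^{-1/4}.$$
With (1.3), these give
$$|u|^4u\,(s,x)=s^{-5/2-i\alpha}|A_0|^4A_0+O\big(\langle x\rangle^{1/2}s^{-11/4+\varepsilon}\big).$$
Let $\widehat W(\zeta)=\int e^{-i\zeta x}W\,dx$. Since $\langle x\rangle^{1/2}W\in L^1$, we obtain, uniformly in $\eta$,
$$T^{3/2+i\alpha}\,\mathfrak D(T,\eta/\sqrt T)=i|A_0|^4A_0\,\widehat W(\eta/\sqrt T)\,\mathfrak F_\alpha(\eta)+O(T^{-1/4+\varepsilon}).$$
Finally, $|\widehat W(\eta/\sqrt T)-\int W|\lesssim|\eta|^{1/2}T^{-1/4}$, and one integration by parts gives $|\mathfrak F_\alpha(\eta)|\lesssim\langle\eta\rangle^{-2}$. ∎
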